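\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Cor}{Corollary}
\newtheorem{Prop}{Proposition}
\theoremstyle{definition}
\newtheorem{Def}{Definition}
\numberwithin{equation}{section}

\newcommand{\HH}{{\mathbb H}^3}
\newcommand{\LH}{{\mathbb L}({\mathbb H}^3)}
\newcommand{\G}{{\mathbb G}}

\begin{document}

\title{Efimov's theorem in hyperbolic 3-space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The oriented geodesics tangent to a surface in hyperbolic 3-space $\HH$ form a null hypersurface in the space $\LH$ of all oriented geodesics. On this hypersurface the neutral K\"ahler metric is a product of two 1-forms.

By estimating these forms we prove that no complete $C^2$ surface in $\HH$ has Gauss curvature $K\leq-1-\epsilon$ with $\epsilon>0$. Nothing is assumed about the derivatives of $K$. If the inequality holds outside a compact set, the surface has finite area and finite total curvature. The same is true in the 3-sphere when $K\leq-\epsilon$.
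\end{abstract}

\maketitle

The space $\LH$ of oriented geodesics of hyperbolic 3-space carries an invariant K\"ahler metric $\G$ of neutral signature \cite{gg1} \cite{salvai}. Georgiou and Guilfoyle \cite{gg2} studied the curvatures of a surface $S\subset\HH$ through the metric that $\G$ induces on its normal geodesics. That metric is a product of two null 1-forms, and they showed that it is flat exactly when $S$ is Weingarten. Here we consider the geodesics tangent to $S$, and a curvature inequality in place of a Weingarten relation. The induced metric is again a product of two null forms. These cannot be integrated exactly, but they can be integrated up to errors controlled by area.

Hilbert \cite{hilbert} proved that ${\mathbb R}^3$ contains no complete surface of constant negative curvature, and Efimov \cite{efimov} \cite{klotz} extended this to $C^2$ surfaces with $K\leq-\epsilon$. Surfaces in ${\mathbb R}^3$ satisfying this inequality outside a compact set were treated by Mendon\c{c}a \cite{mendonca}. In $\HH$ the corresponding inequality is $K\leq-1-\epsilon$. Schlenker \cite{schlenker} ruled it out when $|\nabla K|/|K|^{3/2}$ is bounded, and G\'alvez, Mart\'inez and Teruel \cite{gmt} did so when one principal curvature stays away from zero. To our knowledge, the problem without such extra hypotheses has remained open, both in $\HH$ and in the 3-sphere.

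We settle it as follows:

\vspace{0.1in}
\noindent{\bf Main Theorem}:

{\it Let $S$ be a complete connected $C^2$ immersed surface in $\HH$ and let $\epsilon>0$. If $K\leq-1-\epsilon$ outside a compact subset of $S$, then $S$ has finite area, finite total absolute curvature and finite topological type. The inequality cannot hold on all of $S$.}
\vspace{0.1in}

The overall plan is Efimov's, in the form given to it for space forms by Schlenker: the third fundamental form is shown to have convex ideal boundary, and hence finite area. Efimov also used curves with monotone spherical image, his chains of asymptotic arcs, and our ascending curves play a similar part. The main new step is Proposition \ref{p:two}, which bounds distance in terms of a null form and needs only an integral bound on the curvature.

Section 1 fixes the setting, and Section 2 contains the estimates for the two null forms. The Main Theorem is proved in Section 3. Section 4 shows that it is sharp and gives its analogues in other space forms.

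\section{Geometric Background}

A tangent vector to $\LH$ at $\gamma$ is a Jacobi field $J$ orthogonal to $\gamma$. Up to a constant factor, the neutral metric is \cite{gg1} \cite{salvai}
\begin{equation}\label{e:G}
\G(J,J)=\langle\dot\gamma\times J,J'\rangle .
\end{equation}

Let $S\subset\HH$ be a surface with unit normal $N$ and shape operator $A$. The Gauss equation reads $K=-1+\det A$, and for a $C^2$ surface we take this as the definition of $K$. The estimates below use only the following structure.

\begin{Def}
A {\it Codazzi pair} on a surface $S$ consists of a smooth Riemannian metric $\langle\;,\;\rangle$, with connection $\nabla$ and curvature $K$, and a smooth symmetric endomorphism $A$ of $TS$ such that $(\nabla_XA)Y=(\nabla_YA)X$. The pair is {\it pinched} on a subset if, on that subset,
\begin{equation}\label{e:pinch}
\det A\leq-1,\qquad\qquad c_1\leq\frac{K}{\det A}\leq c_2,
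\end{equation}
for some positive constants $c_1,c_2$.
\end{Def}

If $S\subset\HH$ is smooth and $K\leq-1-\epsilon$, then the induced metric and $A/\sqrt\epsilon$ form a pinched pair, with $c_1=\epsilon$ and $c_2=1+\epsilon$.

The {\it third fundamental form} of a pinched pair is the metric $g=\langle A\,\cdot,A\,\cdot\rangle$. The connection $A^{-1}\nabla A$ preserves $g$, and it is torsion-free by the Codazzi equation. Hence a vector field $\nu$ is parallel along a curve iff $A^{-1}\nu$ is $g$-parallel, and $g$ has curvature
\[
K_g=\frac{K}{\det A}\in[c_1,c_2].
\]

Metric notions refer to $\langle\;,\;\rangle$ unless $g$ is mentioned. We write $|W|$ for the area of a region $W$, $|W|_g$ for its $g$-area, and $k(W)=\int_W|K|$. By (\ref{e:pinch}),
\begin{equation}\label{e:areas}
|W|\leq|W|_g,\qquad\qquad k(W)\leq c_2|W|_g .
\end{equation}

\section{Tangent geodesics in $\LH$}

\subsection{The null forms}

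Let $\nu$ be a unit tangent vector to an oriented surface $S$, and let $\tau$ be its rotation through a right angle. For a tangent vector $V$ at the same point set
\[
\alpha(V)=\langle V,\tau\rangle,\qquad\qquad\beta(V)=\langle AV,\nu\rangle .
\]
These are 1-forms on the unit tangent bundle of $S$, so they can be integrated along any curve which carries a unit vector field $\nu$. We write $\alpha_\nu$ when the field has to be named.

\begin{Prop}
For $S\subset\HH$, map each unit tangent vector $\nu$ of $S$ to the oriented geodesic of $\HH$ with initial velocity $\nu$. The pull-back of $\G$ is $\alpha\beta$.
\end{Prop}
\begin{proof}
A curve $(\Gamma,\nu)$ of unit vectors gives the orthogonal Jacobi field with $J(0)=\alpha(\dot\Gamma)\tau$ and $J'(0)=\langle\nabla_{\dot\Gamma}\nu,\tau\rangle\tau+\beta(\dot\Gamma)N$. Substitute in (\ref{e:G}) and use $\nu\times\tau=N$.
\end{proof}

For the rest of this section we work with a pinched Codazzi pair on an oriented surface.

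\begin{Def}
An {\it ascending curve} is a broken geodesic $\Gamma$, together with a parallel unit field $\nu$ along it, such that $|\alpha(\dot\Gamma)|<2\beta(\dot\Gamma)$ on every segment.
\end{Def}

Such a curve can be started at any $\nu$:

\begin{Prop}\label{p:dir}
For every unit vector $\nu$ there is a unit vector $V$ at the same point with $|\alpha(V)|<2\beta(V)$.
\end{Prop}
\begin{proof}
If $\langle A\nu,\nu\rangle\neq0$, one of $V=\pm\nu$ has $\alpha(V)=0<\beta(V)$. Otherwise $\langle A\nu,\tau\rangle^2=-\det A\geq1$, and one of $V=\pm\tau$ has $|\alpha(V)|=1\leq\beta(V)$.
\end{proof}

\subsection{The first null form}

In a flat surface with $\nu$ parallel, $\alpha$ is the differential of a linear function, and pulling a curve taut does not increase $\int|\alpha|$. We need a curved version of this fact, with an error that does not involve the length of the original curve.

By a {\it polygon} we mean a closed disc bounded by finitely many smooth arcs which meet transversally at the corners.

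\begin{Prop}\label{p:flux}
Let $W$ be a polygon whose boundary consists of two arcs $\sigma$ and $\Gamma$ with the same end points. Suppose that $\sigma$ is a broken geodesic of length $\ell$, and that $W$ has angle at least $\pi$ at each interior vertex of $\sigma$. Let $\nu$ and $\nu'$ be parallel unit fields along $\Gamma$ and $\sigma$ respectively, which agree at the initial point. Then, for every Lipschitz function $\chi:W\rightarrow[0,1]$,
\[
\int_\sigma\chi|\alpha_{\nu'}|\leq\int_\Gamma\chi|\alpha_\nu|+\int_W|\nabla\chi|+|W|+(1+2\ell)\,k(W).
\]
\end{Prop}
\begin{proof}
Fix $k'>k(W)$. Let $\rho$ be the distance to $\sigma$ within $W$, and let $\chi_0=\max(1-\rho,0)$. We first extend $\nu$ from $\Gamma$ to a smooth unit field on $W$ whose connection form $\omega=\langle\nabla\nu,\tau\rangle$ satisfies
\begin{equation}\label{e:gauge}
\int_W\chi_0|\omega|\leq k',\qquad\qquad\int_\sigma|\omega(\dot\sigma)|\leq k'.
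\end{equation}

Take any smooth unit extension $\nu_0$, with connection form $\omega_0$. Then $|d\omega_0|=|K|$, and $\omega_0$ pulls back to zero on $\Gamma$. Choose a cut-off function $\zeta$ which equals 1 near $\Gamma$, is supported within distance $\delta$ of $\Gamma$, and has $|d\zeta|=O(1/\delta)$. Outside discs of radius $O(\delta)$ about the corners and ends of $\Gamma$, let it depend only on the distance to $\Gamma$. Then $d\zeta\wedge\omega_0$ is bounded, independently of $\delta$, outside these discs. So the 2-form $\mu=d((1-\zeta)\omega_0)$ vanishes near $\Gamma$, and as $\delta\rightarrow0$,
\begin{equation}\label{e:collar}
\int_W|\mu|\leq k(W)+o(1),\qquad\int_W|\zeta\omega_0|+\int_\sigma|\zeta\omega_0|=o(1).
\end{equation}

Along a shortest path to $\sigma$ the integral of $\chi_0$ is at most $1/2$. Perturbing and thickening such paths, we see that each point of $W\setminus\Gamma$ is interior to a tube, with coordinates $(s,n)\in[0,1]^2$, which has the following properties. The tube misses $\Gamma$. Each line of constant $n$ starts in $W$, crosses $\sigma$ once, and then stays outside $W$. The integral of $\chi_0$ along its part in $W$ is at most 1.

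Using finitely many tubes and a non-negative partition of unity, write $\mu=\sum\mu_i$ on $W$, where $\mu_i=m_i\,ds\wedge dn$ is supported in the interior of the $i$-th tube. The form
\[
\omega_i=\left(\int_0^sm_i(s',n)\,ds'\right)dn
\]
extends by zero to a smooth form on $W$, and $d\omega_i=\mu_i$. Integration along the lines of constant $n$, with the coarea formula, gives
\[
\int_W\chi_0|\omega_i|\leq\int_W|\mu_i|,\qquad\qquad\int_\sigma|\omega_i(\dot\sigma)|\leq\int_W|\mu_i| .
\]
By (\ref{e:collar}), the form $\omega=\zeta\omega_0+\sum\omega_i$ satisfies (\ref{e:gauge}) when $\delta$ is small. Moreover $\omega-\omega_0$ is closed and vanishes near $\Gamma$, so it equals $d\phi$ with $\phi=0$ on $\Gamma$. Rotating $\nu_0$ through the angle $\phi$ gives the required extension $\nu$.

Let $\sigma_0$ be the set of smooth points of $\sigma$ at which the line of $\nu$ makes an angle greater than $k'$ with the tangent line of $\sigma$. From each point of $\sigma_0$, follow the integral curve of $\pm\nu$ into $W$ until it first meets $\partial W$. It does so by the Poincar\'e--Bendixson theorem, since $\nu$ has no zeros.

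We claim that it does not end on $\sigma$. If it did, it would bound a disc together with a subarc of $\sigma$. Let $\vartheta_0>k'$ and $\vartheta_1\geq0$ be the angles of this disc at the two ends of the integral curve. Measured against $\nu$, the tangent to the boundary of the disc turns through $2\pi$ in total. It does not turn along the integral curve. Along the subarc it turns through at most $k'$, by (\ref{e:gauge}) and the hypothesis on the vertices. Thus
\[
2\pi\leq(\pi-\vartheta_0)+(\pi-\vartheta_1)+k',
\]
a contradiction.

The integral curves therefore run from $\sigma_0$ to $\Gamma$, and their interiors are disjoint. By Sard's theorem, those which end tangentially or at a corner start in a null set. The others fill countably many disjoint flow boxes. We apply the divergence theorem to $\chi\chi_0\nu$ on each box. Since $|\mathrm{div}\,\nu|\leq|\omega|$ and $|\nabla\chi_0|\leq1$, the result is
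\[
\int_{\sigma_0}\chi|\alpha_\nu|\leq\int_\Gamma\chi|\alpha_\nu|+\int_W|\nabla\chi|+|W|+k'.
\]
The rest of $\sigma$ contributes at most $k'\ell$. By (\ref{e:gauge}), the angle between $\nu$ and $\nu'$ along $\sigma$ is at most $k'$, so replacing $\nu$ by $\nu'$ costs at most a further $k'\ell$. Now let $k'\rightarrow k(W)$.
\end{proof}

Two different directions then control distance:

\begin{Prop}\label{p:two}
Let $U$ be a polygon bounded by two broken geodesics $\Gamma_+,\Gamma_-$ issuing from a point $P$, and by a smooth arc $Z$ joining their other ends. We allow $Z$ to be a single point. Let $\nu_\pm$ be parallel unit fields along $\Gamma_\pm$ which make an angle $\vartheta\in(0,\pi/2)$ at $P$, and suppose that $24k(U)\leq\sin\vartheta$. Then the distance $L$ from $P$ to $Z$ within $U$ satisfies
\[
\frac{L\sin\vartheta}{4}\leq\int_{\Gamma_+}|\alpha_{\nu_+}|+\int_{\Gamma_-}|\alpha_{\nu_-}|+2|U|+2k(U)+\frac{4|U|}{L}.
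\]
If $Z$ is a point, the last term may be omitted.
\end{Prop}
\begin{proof}
Let $\sigma$ be a shortest path in $U$ from $P$ to $Z$. It is a simple broken geodesic whose interior vertices are vertices of $\Gamma_\pm$. Let $\nu'_\pm$ be the parallel transports of $\nu_\pm(P)$ along $\sigma$. Put $\chi=1$ if $Z$ is a point, and $\chi=\min(1,2\,\mathrm{dist}_U(\cdot,Z)/L)$ otherwise. In both cases $\int_\sigma\chi\geq L/2$.

Prolong $\Gamma_+$ along $Z$ to the end point of $\sigma$, and prolong $\nu_+$ by parallel transport. The function $\chi$ vanishes on the added arc. The prolonged curve meets $\sigma$ in finitely many points and segments. These occur in the same order on both curves, because $\sigma$ is a simple arc in a disc. Between them the two curves bound polygons $W_j\subset U$ with disjoint interiors. Each $W_j$ has angle at least $\pi$ at the interior vertices of its side on $\sigma$, for otherwise $\sigma$ could be shortened.

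By the Gauss--Bonnet theorem, $\nu_+$ and $\nu'_+$ differ by an angle of at most $k(U)$ at each common point of the two curves. Apply Proposition \ref{p:flux} to every $W_j$, and add the contribution of the common segments:
\[
\int_\sigma\chi|\alpha_{\nu'_+}|\leq\int_{\Gamma_+}|\alpha_{\nu_+}|+\int_U|\nabla\chi|+|U|+k(U)+3Lk(U).
\]
The same inequality holds for $\Gamma_-$.

The fields $\nu'_\pm$ make the constant angle $\vartheta$, so $|\alpha_{\nu'_+}(V)|+|\alpha_{\nu'_-}(V)|\geq\sin\vartheta$ for every unit vector $V$. The two left-hand sides therefore sum to at least $\frac12L\sin\vartheta$. The proposition follows from $6k(U)\leq\frac14\sin\vartheta$ and $|\nabla\chi|\leq2/L$.
\end{proof}

\subsection{The second null form}

The form $\beta$ measures motion across the geodesics of $g$. We use this near a concave edge of the third fundamental form.

\begin{Def}
A {\it concave strip} is a rectangle $[0,a]\times(0,z_0]$, with coordinates $(x,z)$, carrying a pinched Codazzi pair for which
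\[
g=dz^2+E^2dx^2,\qquad\tfrac12\leq E\leq1,\qquad\kappa\leq E_z\leq1,
\]
where $\kappa$ is a positive constant.
\end{Def}

Nothing is assumed about $\langle\;,\;\rangle$ as $z\rightarrow0$, beyond (\ref{e:pinch}). Below, the constants $C$ and the required smallness of $h$ depend only on $\kappa$, $c_2$ and $z_0$. Given a point $P=(x_0,h)$, set
\[
\theta=\tfrac14\sqrt{\kappa h},\qquad w=4\sqrt{h/\kappa},\qquad D=[x_0-w,x_0+w],\qquad Q=D\times[h/2,2h].
\]

\begin{Prop}\label{p:curves}
Suppose that $h$ is small and $D\subset(0,a)$. Then there are two ascending curves $(\Gamma_\pm,\nu_\pm)$ from $P$ to the line $z=2h$, lying in the interior of $Q$ except for their ends and meeting in finitely many points, such that
\begin{enumerate}
\item[(i)] $\int_{\Gamma_\pm}\beta\leq3h$;
\item[(ii)] $\Gamma_\pm(t)$ lies on a graph $z=f_\pm(x,t)$ over $D$, with $0<\partial_tf_\pm\leq2\beta(\dot\Gamma_\pm)$;
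\item[(iii)] for all $s,t$, the function $f_+(\cdot,s)-f_-(\cdot,t)$ has positive derivative at each of its zeros;
\item[(iv)] at each common point, the angle between $\nu_+$ and $\nu_-$ lies in $[\theta,3\theta]$.
\end{enumerate}
\end{Prop}
\begin{proof}
Write the $g$-unit tangent of a graph $z=f(x)$ as $\cos\psi\,E^{-1}\partial_x+\sin\psi\,\partial_z$. The graph is a $g$-geodesic iff
\begin{equation}\label{e:geod}
\frac{df}{dx}=E\tan\psi,\qquad\qquad\frac{d\psi}{dx}=E_z .
\end{equation}
Call a solution a {\it chord} if its initial values $\eta=f(x_0)$ and $\psi_0=\psi(x_0)$ satisfy $h/2<\eta<3h$ and $|\psi_0|<2\theta$. As $x$ moves away from $x_0$, a chord can descend only over a distance $2\theta/\kappa=w/8$, and it descends by at most $4\theta^2/\kappa=h/4$. Hence it exists over all of $D$, where
\begin{equation}\label{e:chord}
\eta-h/4\leq f\leq Ch,\qquad|\psi|\leq C\sqrt h,\qquad f(x_0\pm w)\geq\frac\kappa4\left(\frac{7w}{8}\right)^2>3h .
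\end{equation}

Choose $\nu_\pm(P)$ so that $A^{-1}\nu_\pm$ is the upward $g$-unit normal of the chord with $\eta=h$ and $\psi_0=\pm\theta$. Consider any ascending curve $(\Gamma,\nu)$ in $Q$ with one of these initial values. To $\Gamma(t)$ attach the $g$-geodesic through it with normal $A^{-1}\nu$.

The field $A^{-1}\nu$ is $g$-parallel along $\Gamma$, and $g(\dot\Gamma,A^{-1}\nu)=\beta(\dot\Gamma)$. So the normal component $j$ of the Jacobi field of this family has $j=\beta(\dot\Gamma)$ and $j'=0$ at $\Gamma(t)$. As long as the geodesic is a chord, and $\Gamma(t)$ lies on its part over $D$, the equation $j''=-K_gj$ gives
\[
\tfrac12\beta(\dot\Gamma)\leq j\leq\beta(\dot\Gamma),\qquad\qquad|j'|\leq C\sqrt h\,\beta(\dot\Gamma)
\]
along it. Now $\partial_tf=j/\cos\psi$. Also $\dot\psi_0$ is the value of $j'$ at $x_0$, since the line $x=x_0$ is a $g$-geodesic. Thus $\dot\eta\geq\frac12\beta(\dot\Gamma)$, while $\eta\leq9h/4$ by (\ref{e:chord}), because $\Gamma\subset Q$. It follows that
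\[
h\leq\eta\leq9h/4,\qquad\int_\Gamma\beta\leq3h,\qquad|\psi_0\mp\theta|\leq Ch^{3/2}.
\]
By continuity and (\ref{e:chord}), the geodesic remains a chord, and $\Gamma$ meets neither the bottom nor the sides of $Q$. This proves (i) and (ii) for every such curve.

To construct the curves, we use Proposition \ref{p:dir} and the compactness of $Q$. There is a $\delta>0$ such that, for each unit vector $\nu$ over $Q$, the unit vectors $V$ with $2\beta(V)-|\alpha(V)|>\delta$ form a non-empty open set. Along the geodesic in such a direction, with $\nu$ parallel, the quantity $2\beta-|\alpha|$ exceeds $\delta/2$ for a fixed short length. Each step of this length adds a fixed amount to $\int\beta$, so by (i) we reach $z=2h$ in finitely many steps. Construct $\Gamma_+$ first. At each step of $\Gamma_-$, avoid the finitely many directions which would give an overlap with a segment of $\Gamma_+$. The two curves then meet in finitely many points.

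Finally, $|E_{zz}|=K_gE\leq c_2$. By (\ref{e:geod}) and (\ref{e:chord}), the angle functions of any two chords, one from each family, satisfy
\[
|\psi_+(x)-\psi_-(x)-2\theta|\leq Ch^{3/2}\leq\theta\qquad\mbox{on }D.
\]
This gives (iii). It also gives (iv), since $A$ is an isometry from $g$ to $\langle\;,\;\rangle$.
\end{proof}

\subsection{Distance in a concave strip}

Combining the estimates for the two null forms, we have:

\begin{Thm}\label{t:step}
In a concave strip, let $P=(x_0,h)$ with $h$ small and $D\subset(0,a)$. Then $P$ can be joined, by a path of $\langle\;,\;\rangle$-length at most $C\sqrt h$, to a point of $D\times[3h/2,2h]$.
\end{Thm}
\begin{proof}
Take the curves of Proposition \ref{p:curves}. They are simple, by (ii). Choose $h'\in(3h/2,2h)$ so that the line $z=h'$ is transverse to both and misses their vertices, and stop each curve when it first meets this line. By (\ref{e:areas}),
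\begin{equation}\label{e:Q}
|Q|+k(Q)\leq Ch^{3/2}.
\end{equation}
In particular $24k(Q)\leq\sin\theta$.

Let $s_0=t_0=0$ be the initial parameter values. Given $(s_i,t_i)$, let $s_{i+1}$ be the least $s>s_i$ such that $\Gamma_+(s)=\Gamma_-(t)$ for some $t>t_i$, and let $t_{i+1}$ be this value of $t$. The process stops after finitely many steps, at $(s_n,t_n)$. Put $P_i=\Gamma_+(s_i)$. For $i<n$ the arcs $\Gamma_+([s_i,s_{i+1}])$ and $\Gamma_-([t_i,t_{i+1}])$ bound a polygon $U_i\subset Q$. Let $\Delta_i$ be the sum of the integrals of $\beta$ over these two arcs. By (i), $\sum\Delta_i\leq6h$.

The polygons may overlap, so we estimate their areas separately. The boundary of $U_i$ lies in the union of the two bands over $D$ given by
\[
f_+(x,s_i)\leq z\leq f_+(x,s_{i+1}),\qquad\qquad f_-(x,t_i)\leq z\leq f_-(x,t_{i+1}).
\]
Any point of $Q$ outside this union can be joined to $\partial Q$ without meeting it. If the point is above both bands, or below both, move vertically. If it is above the first and below the second, then by (iii) the gap between them stays open all the way to the left end of $D$. In the remaining case the gap stays open to the right end.

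Hence $U_i$ itself lies in the union of the bands, and (ii) gives $|U_i|_g\leq4w\Delta_i\leq\Delta_i$. By (iv), Proposition \ref{p:two} applies to $U_i$ with $Z$ a point. Using $|\alpha|<2\beta$ and (\ref{e:areas}), we find that $\mathrm{dist}(P_i,P_{i+1})\leq C\Delta_i/\theta$. Therefore
\[
\mathrm{dist}(P,P_n)\leq Ch/\theta\leq C\sqrt h .
\]

If $P_n$ lies on $z=h'$, we are done. If not, the remaining parts of $\Gamma_\pm$ meet only at $P_n$, and together with a segment $Z$ of $z=h'$ they bound a polygon $U\subset Q$. By Proposition \ref{p:two}, (i) and (\ref{e:Q}), the distance $L$ from $P_n$ to $Z$ within $U$ satisfies
\[
\sqrt h\,L\leq Ch+Ch^{3/2}/L .
\]
Thus $L\leq C\sqrt h$, and the theorem follows.
\end{proof}

\begin{Cor}\label{c:bounded}
In a concave strip, for each $\delta>0$ there is an $h_0>0$ such that every point lies within a uniformly bounded $\langle\;,\;\rangle$-distance of the set
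\[
Y=\{z\geq h_0\}\cup\{x\leq\delta\}\cup\{x\geq a-\delta\}.
\]
\end{Cor}
\begin{proof}
Choose $h_0$ so that Theorem \ref{t:step} applies at every point outside $Y$. Apply it repeatedly until $Y$ is reached. Each step multiplies $z$ by at least $3/2$, so the total length is at most $C\sqrt{h_0}\sum_{i\geq0}(2/3)^{i/2}$.
\end{proof}

\section{Complete surfaces in $\HH$}

We first prove the result for Codazzi pairs.

\begin{Thm}\label{t:codazzi}
Let $S$ be a connected surface with a Codazzi pair whose metric $\langle\;,\;\rangle$ is complete. If the pair is pinched outside a compact set, then $|S|$ and $k(S)$ are finite. The pair cannot be pinched on all of $S$.
\end{Thm}
\begin{proof}
The second statement follows from the first. Indeed, if the pair were pinched everywhere, the universal cover would be complete, simply connected and negatively curved, and so would have infinite area.

For the first statement we may assume that $S$ is not compact. Choose a non-empty compact domain $B$ with smooth boundary, such that the pair is pinched outside a compact subset of its interior. Let $g$ be a smooth metric on $S$ which equals the third fundamental form outside $B$. By (\ref{e:areas}), it suffices to show that $g$ has finite area.

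Let $R(P)$ be the supremum of the radii for which the closed $g$-ball about $P$ is compact. Either $R\equiv\infty$, or $R$ is positive, finite and 1-Lipschitz with respect to $g$. By the local form of the Hopf--Rinow theorem, every unit speed $g$-geodesic from $P$ exists on $[0,R(P))$. If $R(P)$ is finite, at least one of them cannot be continued further.

Fix $0<b_0\leq\min(1,1/c_2)$ with $R>2b_0$ on $B$. We claim that every $g$-geodesic $\gamma:[0,a]\rightarrow S$ satisfies
\begin{equation}\label{e:convex}
R(\gamma(x))\geq\min\{b_0,R(\gamma(0)),R(\gamma(a))\}\qquad\mbox{for all }x.
\end{equation}

Suppose not, and let $m$ be the minimum of $R\circ\gamma$, attained at $x_*$. Take $\gamma$ to have unit speed. After passing to a subarc, we may assume that $R\leq b_0$ along $\gamma$, and that $R>m$ at both ends. Let $c:[0,m)\rightarrow S$ be a unit speed $g$-geodesic from $\gamma(x_*)$ which cannot be continued. Then $R(c(y))\leq m-y$. It follows that $c$ is $g$-orthogonal to $\gamma$. Otherwise, for small $y$, some point of $\gamma$ would be at $g$-distance less than $y$ from $c(y)$, and at that point $R<m$.

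Let $F(x,y)$ be the normal $g$-exponential map of $\gamma$ on the side of $c$. It is defined on $[0,a]\times[0,m)$. Its image misses $B$, because $R<2b_0$ there. We have $F^*g=dy^2+E^2dx^2$, where
\[
E_{yy}=-K_gE,\qquad E(x,0)=1,\qquad E_y(x,0)=0 .
\]
Since $m<b_0$, this gives $\frac12\leq E\leq1$ and $\frac12c_1y\leq-E_y\leq1$. So $F$ is an immersion. Pull the Codazzi pair back by $F$ and put $z=m-y$. The part $0<z\leq m/2$ is then a concave strip, with $\kappa=c_1m/4$.

As $R>m$ at the ends of $\gamma$, the map $F$ extends continuously to $y=m$ for $x\leq\delta$ and for $x\geq a-\delta$, where $\delta>0$ is small. Hence the set $Y$ of Corollary \ref{c:bounded} has relatively compact image in $S$. By that corollary, the image of the whole strip is bounded for $\langle\;,\;\rangle$. This metric is complete, so the image is relatively compact. But then $c$ stays in a compact set and can be continued. This contradiction proves (\ref{e:convex}).

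Now let $P\in S\setminus B$, and join $B$ to $P$ by a path. Choose $b>0$ so that $2b<b_0$ and $R>2b$ on this path, and put $S_b=\{R\geq b\}$. The $g$-neighbourhood of radius $b/2$ of a compact subset of $S_b$ is relatively compact. By induction, the paths in $S_b$ of bounded $g$-length which start in $B$ stay in a compact set. So there is a $g$-shortest path $\gamma$ from $B$ to $P$ within $S_b$.

Sufficiently close points of $\gamma$ are joined by a unique minimizing $g$-geodesic of $S$, and this lies in $S_b$ by (\ref{e:convex}). Thus $\gamma$ is a $g$-geodesic. Applying (\ref{e:convex}) to $\gamma$ itself, we get $R\geq2b$ along it. Hence all nearby paths lie in $S_b$, and $\gamma$ is shortest among all nearby paths from $B$ to $P$. It therefore leaves $\partial B$ orthogonally, does not return to $B$, and has non-negative second variation. Since $K_g\geq c_1$ along it, its $g$-length is at most $\pi/\sqrt{c_1}$.

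We have shown that $S\setminus B$ is covered by the normal $g$-exponential map of $\partial B$, restricted to the part of $\partial B\times[0,\pi/\sqrt{c_1}]$ on which it is defined. The Jacobian of this map is bounded, because $K_g$ is bounded on $S$. So $g$ has finite area.
\end{proof}

We can now prove the result stated at the outset.

\vspace{0.1in}
\noindent{\bf Main Theorem}:

{\it Let $S$ be a complete connected $C^2$ immersed surface in $\HH$ and let $\epsilon>0$. If $K\leq-1-\epsilon$ outside a compact subset of $S$, then $S$ has finite area, finite total absolute curvature and finite topological type. The inequality cannot hold on all of $S$.}

\begin{proof}
Smooth maps are dense in the strong $C^2$ topology \cite[Chapter 2]{hirsch}, and the induced metric and $K=-1+\det A$ depend continuously on the 2-jet of the immersion. So there is a smooth immersion of $S$ whose induced metric is within a factor 2 of the given one, and whose curvature differs from the given one by less than $\epsilon/2$ everywhere. It is complete, and each conclusion for it implies the same conclusion for the given immersion. Replacing $\epsilon$ by $\epsilon/2$, we may assume that $S$ is smooth.

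Pass, if necessary, to the double cover on which a unit normal is defined. The induced metric and $A/\sqrt\epsilon$ form a Codazzi pair, which is pinched on the set where $K\leq-1-\epsilon$. Theorem \ref{t:codazzi} shows that the area and total absolute curvature of $S$ are finite, and that the inequality cannot hold everywhere. Finally, by Huber's theorem \cite{huber}, a complete surface of finite total absolute curvature is homeomorphic to a closed surface with finitely many points removed.
\end{proof}

\section{Examples}

\subsection{Helicoids}

The inequality $K\leq-1-\epsilon$ cannot be weakened to $K<-1$. In the hyperboloid model, the helicoid
\[
(u,v)\mapsto(\cosh u\cosh v,\;\cosh u\sinh v,\;\sinh u\cos v,\;\sinh u\sin v)
\]
has the complete metric $du^2+\cosh(2u)\,dv^2$. Its area is infinite, and its curvature is $K=-1-1/\cosh^2(2u)$.

\subsection{Cusps}

Non-compact surfaces which satisfy the inequality outside a compact set do exist. Rotate about a geodesic the unit speed planar curve whose distance $r(s)$ from the axis is given by $\sinh r=e^{-\lambda s}$, where $\lambda>1$. Such a curve exists for all large $s$, since $|r'|<1$ there. The induced metric is $ds^2+e^{-2\lambda s}d\phi^2$, so $K=-\lambda^2$. Closing this end with a disc gives a complete surface of finite area.

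The universal cover of the end contains geodesic discs of arbitrarily large radius. So the inequality $K\leq-1-\epsilon$ does not bound the radius of an immersed disc, and the Main Theorem has no local version of that kind.

\subsection{Other Space Forms}

Theorem \ref{t:codazzi} does not refer to the ambient space, and so it also gives:

\begin{Thm}
Let $\epsilon>0$. The conclusions of the Main Theorem hold for complete connected $C^2$ immersed surfaces in each of the following settings:
\begin{enumerate}
\item surfaces in the unit 3-sphere, with the inequality $K\leq-\epsilon$;
\item spacelike surfaces in anti-de Sitter 3-space of curvature $-1$, with the inequalities $-1+\epsilon\leq K\leq-\epsilon$.
\end{enumerate}
\end{Thm}
\begin{proof}
Reduce to smooth surfaces as before. In the first case $K=1+\det A$, and $A$ satisfies (\ref{e:pinch}) with $c_1=\epsilon/(1+\epsilon)$ and $c_2=1$. In the second case $K=-1-\det A$, and $A/\sqrt\epsilon$ satisfies (\ref{e:pinch}) with $c_1=\epsilon^2$ and $c_2=1$. Now apply Theorem \ref{t:codazzi} and Huber's theorem.
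\end{proof}

Both settings were considered in \cite{schlenker} under a bound on the gradient of the curvature. In ${\mathbb R}^3$ we have $K=\det A$, and the same argument recovers the theorem of Efimov.

\end{document}
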